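\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\G{\mathcal G}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\newcommand{\Part}[1]{\vspace{1cm}\centerline{\Large\bf #1}\medskip}

\title{The Kupka--Smale theorem for delay equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For a generic ordinary differential equation, equilibria and periodic orbits are hyperbolic and their invariant manifolds meet transversally. For retarded equations only the first half of this statement has been available, and for $\dot x(t)=f(x(t-1))$ not even that. We prove both halves, in every dimension, for general smooth retarded equations, for equations with prescribed discrete delays, and for $\dot x(t)=-\mu x(t)+f(x(t-1))$ with $\mu$ fixed. In the last class, perturbations of $f$ may have no effect at first order. We show that generically their effect at second order has infinite rank, and that this suffices. Part I sets up the tools, Part II establishes transversality, and Part III removes Floquet multipliers from the unit circle.
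\end{abstract}

\section{Introduction}

The qualitative theory of delay equations is modelled on that of ordinary differential equations (ODE). One first finds a variation-of-constants formula and then uses it to measure how solutions respond when the equation is changed. Diekmann and Verduyn Lunel \cite{DVL} gave this formula a natural setting by pairing bounded Borel functions with measures, and they put forward the nonlinear theory as the next task.

For retarded equations the local part of the nonlinear theory is in place \cite{DGVW,HVL}. The global part begins, for ODE, with the theorem of Kupka \cite{Ku} and Smale \cite{Sm}: generically, all equilibria and periodic orbits are hyperbolic and all connections between them are transversal. Oliva \cite{Ol} proved generic hyperbolicity of equilibria for retarded equations. In 1977 Mallet-Paret \cite{MP} did the same for periodic orbits, both for general equations and for $\dot x(t)=f(x(t),x(t-1))$. Two questions remained, see \cite[Chapter 4]{HMO}, and to our knowledge they have been open since:
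\begin{itemize}
\item[--] Is transversality generic? Neither the solution operators nor the adjoints of their derivatives need be injective, and there is no flow box in which to perturb.
\item[--] Is hyperbolicity of periodic orbits generic for $\dot x(t)=f(x(t-1))$? A scalar periodic solution passes through each value in the interior of its range at least twice. A change of $f$ acts at all of these moments, and the effects may cancel.
\end{itemize}
The second question concerns the best known examples. The equations of Wright (after a change of variable), Mackey--Glass and Nicholson all have a linear decay term, possibly zero, and one nonlinear function of $x(t-1)$. A theorem about generic functionals says nothing about so thin a class.

We answer both questions affirmatively. Let $C=C([-1,0],\R^n)$, write $x_t(\theta)=x(t+\theta)$, and consider
\begin{equation}\label{eq}
\dot x(t)=F(x_t)
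\end{equation}
in one of three classes.
\begin{itemize}
\item[(I)] $F:C\to\R^n$ is $C^\infty$, and $F$ and its derivatives are bounded on bounded sets.
\item[(II)] $F(\phi)=f(\phi(-\tau_0),\dots,\phi(-\tau_m))$, with $0=\tau_0<\dots<\tau_m=1$ fixed and $f\in C^k(\R^{n(m+1)},\R^n)$.
\item[(III)] $F(\phi)=-\mu\phi(0)+f(\phi(-1))$, with $\mu\in\R$ fixed and $f\in C^k(\R^n,\R^n)$.
\end{itemize}
Here $n\ge1$ and $1\le k\le\infty$. Each class carries the topology of uniform convergence on bounded sets of each of the derivatives involved, and is a Baire space.

\begin{theorem}\label{main}
In each of the classes {\rm (I), (II), (III)} there is a residual set of equations for which
\begin{itemize}
\item[\rm(i)] all equilibria and all periodic orbits are hyperbolic;
\item[\rm(ii)] all homoclinic and heteroclinic connections between them are transversal.
\end{itemize}
In classes {\rm (II)} and {\rm (III)} one can require in addition that all global unstable manifolds are injectively immersed.
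\end{theorem}

What is new is (ii) in all three classes, and (i) for periodic orbits in class (III). The known cases of (i) come out of the same proof.

\smallskip
\noindent{\sl On terminology.} A \emph{critical element} is an equilibrium or a periodic orbit. Periodic solutions are nonconstant. The \emph{scalar case} always means class (III) with $n=1$.
\smallskip

We borrow several ideas. Transversality is expressed through the adjoint equation as in Hale and Lin \cite{HL}, and is combined with the Sard--Smale theorem as in work on parabolic equations \cite{BP,BJR}. Following Mallet-Paret, we use analytic approximation and Nussbaum's theorem \cite{Nu} to control self-intersections. The principle that a condition of infinite rank fails generically is due to Henry \cite{He}, who used it for perturbations of the domain of a boundary value problem. The main new step is a computation of second variations. It shows that a pair of perturbations of $f$ detects a single point of the planar curve $(x(t),x(t-1))$, although each of them sees only one coordinate.

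Sections 2--4 reduce the problem to maps with finite dimensional range. Section 5 explains the main idea, and Sections 6 and 7 use it to prove transversality. Section 8 deals with Floquet multipliers and Section 9 completes the proof. An appendix collects what we need about invariant manifolds.

\Part{Part I: Reduction to finite dimensions}

\section{Connections and adjoint solutions}

Let $x$ be a bounded solution of \eqref{eq} on $\R$ and put $L(t)=DF(x_t)$. Elements of $C^*$ are measures, so they act on bounded Borel functions too. The solution operators $U(t,s)$ of $\dot v=L(t)v_t$ extend to such functions. Let $q(0)=I$ and $q(\theta)=0$ for $\theta<0$. The solutions of $\dot v=L(t)v_t+b(t)$ satisfy
\begin{equation}\label{voc}
v_t=U(t,s)v_s+\int_s^tU(t,r)q\,b(r)\,dr ,
\end{equation}
where the integral is defined by pairing with measures. See \cite[Chapter 6]{HVL} for the formula and \cite{DVL} for this reading of it.

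An \emph{adjoint solution} is a family $\ell_t\in C^*$, $t\in\R$, with $\ell_s=\ell_tU(t,s)$ for $s\le t$. We associate with it the row vector $\psi(t)=\ell_{t+1}U(t+1,t)q$. Formula \eqref{voc} gives
\begin{equation}\label{green}
\ell_tv_t-\ell_sv_s=\int_s^t\psi(r)b(r)\,dr .
\end{equation}
Any $v_s\in C$ can be continued by a function that is smooth after time $s$ and eventually zero. So $\psi=0$ a.e.\ implies $\ell=0$.

In classes (II) and (III) we have $L(t)\phi=\sum_{j=0}^mA_j(t)\phi(-\tau_j)$, where for (III) we put $m=1$, $\tau_0=0$, $\tau_1=1$. Taking $v$ of compact support in \eqref{green}, we find that
\begin{equation}\label{adj}
-\dot\psi(t)=\sum_{j=0}^m\psi(t+\tau_j)A_j(t+\tau_j).
\end{equation}

An equilibrium is \emph{hyperbolic} if it has no characteristic root on the imaginary axis. The \emph{multipliers} of a periodic solution with minimal period $p$ are the nonzero eigenvalues of $U(p,0)$. The solution is \emph{nondegenerate} if the multiplier $1$ is algebraically simple, and \emph{hyperbolic} if moreover no other multiplier has modulus one.

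A \emph{connection} is a solution on $\R$, neither constant nor periodic, such that $x_t$ tends to critical elements $\Gamma^\pm$ as $t\to\pm\infty$. We allow $\Gamma^-=\Gamma^+$. If $\Gamma^\pm$ are hyperbolic, there are an integer $j$ and constant or periodic solutions $\gamma^\pm$, each having a period in $[1,j]$, such that
\begin{equation}\label{tail}
|x(t)-\gamma^\pm(t)|\le je^{-|t|/j}\qquad\text{for }\pm t\ge0 .
\end{equation}

\begin{definition}
A connection between hyperbolic critical elements is transversal if, for large $T$,
\[
U(T,-T)\,T_{x_{-T}}W^u_{\rm loc}(\Gamma^-)+T_{x_T}W^s_{\rm loc}(\Gamma^+)=C .
\]
\end{definition}

The following criterion is known, cf.\ \cite{HL}. The argument is recalled in the appendix.

\begin{lemma}\label{crit}
Such a connection fails to be transversal if and only if it has a nonzero adjoint solution that decays exponentially as $t\to\pm\infty$. A hyperbolic critical element has no adjoint solution of this kind.
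\end{lemma}

\section{Analytic perturbations and a second order Sard lemma}

In class (II) put $K\phi=(\phi(-\tau_j))_{j=0}^m$, and in class (III) put $K\phi=\phi(-1)$. In class (I), let $K$ run through the evaluations at finite sets of rational points. If $h$ is a function on the range of $K$, we use the same letter for $h\circ K$.

Enumerate as $g_1,g_2,\dots$ the maps $e\cos(\omega\cdot K\phi)$ and $e\sin(\omega\cdot K\phi)$, with $e$ a standard basis vector and $\omega$ a rational vector. Let $|\omega_i|$ be the $\ell^1$ norm of the frequency of $g_i$. We regard an element $(c_i)$ of the separable Banach space $\G=\ell^1$ as the perturbation
\[
g=\sum_ic_ie^{-|\omega_i|^2}g_i .
\]
Each derivative of $g$ is bounded by a multiple of $\sum|c_i|$. In classes (II) and (III), $g$ is an entire function of $K\phi$.

Until the end of Section 8 we fix $F_0$ in one of the classes, with polynomial $f$ in (II) and (III), and we study the equations $F_0+g$, $g\in\G$.

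\begin{lemma}\label{analytic}
Consider class {\rm(II)} or {\rm(III)} with $f$ entire. Every bounded solution $x$ on $\R$ is real analytic. So is every solution of the variational equation or of \eqref{adj} along $x$ that is bounded on $\R$.
\end{lemma}

\begin{proof}
(Cf.\ \cite{Nu}.) Each of $u=x$, $(x,v)$, $(x,\psi)$ is a bounded solution of an equation $\dot u(t)=H(u(t+s_1),\dots,u(t+s_l))$ with $H$ entire. So $t\mapsto u(t+\cdot)$ solves an ODE with holomorphic right hand side in the Banach space of bounded continuous functions on $\R$. It is therefore analytic.
\end{proof}

Call a set of tuples $(g,\dots)$ \emph{negligible} if its projection on $\G$ is meagre. We use the Sard--Smale theorem \cite{Sm2} in the following form. Let $\Phi$ be a $C^r$ submersion from an open subset of $\G\times\R^d$ to a finite dimensional space $E$, with $r>\max(0,d-\dim E)$. Then the zeros $(g,a)$ of $\Phi$ at which $D_a\Phi$ is not onto form a negligible set.

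\begin{lemma}\label{sard}
Let $\Delta$ and $\Phi$ be defined near the origin of $\G\times\R^d$.
\begin{itemize}
\item[\rm(a)] Suppose that $\Delta$ is a $C^1$ map into a Banach space and that $D_g\Delta(0,0)$ has infinite rank. Then the zeros of $\Delta$ near the origin form a negligible set.
\item[\rm(b)] Suppose that $\Phi$ is a $C^r$ map into $E$, with $r>\max(1,d-\dim E)$. Suppose that for every nonzero $\eta\in E^*$ with $\eta D\Phi(0,0)=0$ the bilinear form $\eta D_g^2\Phi(0,0)$ has infinite rank. Then the zeros of $\Phi$ near the origin at which $D_a\Phi$ is not onto form a negligible set.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Compose $\Delta$ with a linear map so as to obtain a submersion into $\R^{d+1}$. Its derivative with respect to $a$ is never onto, so the Sard--Smale theorem applies to all its zeros.

(b) Let $\eta_0$ be a unit vector in $E^*$. If $\eta_0D\Phi(0,0)\ne0$, then $\eta D\Phi(g,a)\neq0$ near $(0,0,\eta_0)$. Otherwise (a) applies to
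\[
\Delta(g,(a,\eta))=\eta D_g\Phi(g,a)\in\G^* .
\]
The unit sphere of $E^*$ is compact. So in some neighbourhood of the origin the points at which $\Phi$ is not a submersion form a negligible set. Apply the Sard--Smale theorem on the open complement of that set.
\end{proof}

To prove that a rank is infinite we use three remarks.
\begin{itemize}
\item[(R1)] A pointwise limit of bilinear forms of rank at most $R$ has rank at most $R$.
\item[(R2)] A bounded subset of a finite dimensional space of continuous functions on a compact interval is equicontinuous.
\item[(R3)] Trigonometric polynomials with rational frequencies are $C^2$ dense on balls. All linear and bilinear expressions in $h$ below are continuous for the $C^2$ norm on a large ball. So identities and rank bounds that hold on $\G$ extend to all smooth functions $h$ of $K\phi$.
\end{itemize}

From now on an \emph{orbit} is a periodic solution or a connection between hyperbolic critical elements. We record a periodic orbit of $F_0+g$ as $(g,x,p)$, with $p$ the minimal period. For each $j$, we record a connection satisfying \eqref{tail} as $(g,x,\gamma^-,\gamma^+)$. With locally uniform convergence for the solutions, these tuples form countably many separable metric spaces. By Lindel\"of's theorem, \emph{a set of orbits is negligible as soon as it is negligible near each of its own points}. In local arguments we translate the base point to $g=0$ and call its equation $F$.

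\section{The reduced map and its first two derivatives}

Let $x$ be an orbit of $F$. If $x$ is periodic, we choose an odd prime $N$ so large that $P=Np>5$ and
\begin{equation}\label{prime}
\text{distinct multipliers of modulus one have distinct $N$-th powers,}
\end{equation}
and we put $J=[0,P]$. The reason for passing to a multiple is that the semiflow $S_g(t)\phi$ of $F+g$ is $C^r$ in $(t,\phi,g)$ only for $t>r$. If $x$ is a connection, we put $N=1$ and $J=\R$. In both cases let
\[
\|h\|_*=\sup_{s\in\R}\int_s^{s+1}|h(x_t)|\,dt .
\]

\begin{lemma}\label{red}
There are a finite dimensional space $E$, a map $\Phi(g,a)\in E$ as smooth as Lemma \ref{sard}{\rm(b)} requires, and solutions $x(t;g,a)$ of $F+g$ with $x(\cdot\,;0,0)=x$, such that the following holds. The solutions are $C^2$ in $(t,g,a)$ for small $(g,a)$ and $t$ in any given compact interval, contained in $(3,\infty)$ in the periodic case.
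\begin{itemize}
\item[\rm(i)] Every nearby orbit equals $x(\cdot\,;g,a)$ for a nearby zero $(g,a)$ of $\Phi$. If $D_a\Phi$ is onto at that zero, the orbit is nondegenerate, respectively transversal.
\item[\rm(ii)] Let $0\ne\eta\in E^*$, and for a connection assume $\eta D_a\Phi(0,0)=0$. There is a nonzero adjoint solution, $p$-periodic respectively exponentially decaying, such that
\begin{align}
\eta D_g\Phi(0,0)h&=\int_J\psi(t)h(x_t)\,dt,\label{first}\\
\eta D^2_g\Phi(0,0)(h_1,h_2)&=\int_J\psi(t)\bigl[Dh_1(x_t)\Xi_2(t)+Dh_2(x_t)\Xi_1(t)\nonumber\\
&\hspace{2.5cm}+D^2F(x_t)(\Xi_1(t),\Xi_2(t))\bigr]dt.\label{second}
\end{align}
Here $\Xi(t)\in C$ depends linearly on $h$, and $\Xi_i$ belongs to $h_i$.
\item[\rm(iii)] The function $u(t)=\Xi(t)(-1)$ is piecewise $C^1$. It has at most one discontinuity, at a point independent of $h$, and
\begin{equation}\label{Xi}
\|\Xi(t)\|+|\dot u(t)-h(x_{t-1})|=O\bigl((1+|t|)\|h\|_*\bigr).
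\end{equation}
On the given compact interval, $\xi=D_gx(\cdot\,;0,0)h$ satisfies
\begin{equation}\label{xi}
|\xi(t)|+|\dot\xi(t)-h(x_t)|=O(\|h\|_*).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Connections are treated in the appendix, so let $x$ be periodic. The operator $M=U(P,0)$ is compact. Choose a complement $E$ of the range of $M-I$ that consists of smooth functions, and a projection onto $\ker(M-I)$. For $a=(a_1,a_2)\in\ker(M-I)\times\R$, the implicit function theorem gives a unique $\phi$ near $x_0$ such that $\phi-x_0$ projects to $a_1$ and
\begin{equation}\label{per}
\Phi(g,a):=S_g(P+a_2)\phi-\phi\in E .
\end{equation}
Let $x(\cdot\,;g,a)$ start at $\phi$. The map $\Phi$ is $C^3$ and $d-\dim E=1$.

Consider a zero of $\Phi$, with solution $\tilde x$ and period map $\tilde M$ over the time $P+a_2$. There $D_a\Phi$ is onto exactly when the range of $\tilde M-I$ and the vector $\dot{\tilde x}_0$ span $C$. This says that $1$ is an algebraically simple eigenvalue of $\tilde M$, and (i) follows.

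Extend $\eta$ by zero on the range of $M-I$. The resulting functional is fixed by $M$, and by \eqref{prime} it is fixed by $U(p,0)$. So it generates a $p$-periodic adjoint solution. Put $\Xi(t)=\xi_t$. The first and second derivatives of $x(\cdot\,;g,0)$ solve the variational equation with the forcing terms that appear in \eqref{first} and \eqref{second}. Thus \eqref{green} yields (ii).

The function $\xi_0$ projects to zero, and $(M-I)\xi_0+\int_0^PU(P,t)q\,h(x_t)\,dt\in E$. Hence $\xi_0$ and $D_g\Phi(0,0)h$ are $O(\|h\|_*)$. This gives \eqref{xi} on compact subsets of $[0,\infty)$, and \eqref{Xi} for $t\ge1$. For $0\le t\le1$ use $\xi_0=\xi_P-D_g\Phi(0,0)h$ and the smoothness of the elements of $E$.
\end{proof}

\Part{Part II: Transversality}

\section{Why second derivatives help}

This section serves as motivation only. By \eqref{first}, the first order effect of a perturbation is its integral against the image of the measure $\psi(t)\,dt$ under $t\mapsto Kx_t$. If this curve is essentially injective, the image cannot vanish. In the scalar case it can. For $\dot x(t)=-\frac\pi2x(t-1)$ we may take $x(t)=\psi(t)=\cos\frac{\pi t}2$. Then $\psi(t)$ is a multiple of $\dot x(t-1)$, and \eqref{first} is zero for every $h$.

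Now let $h_1$ and $h_2$ be concentrated near values $c_1$ and $c_2$. When $x$ passes through $c_2$, the perturbation $h_2$ gives the solution a sharp kick one time unit later. The derivative $h_1'$ in \eqref{second} picks up this kick only if $x$ is passing through $c_1$ at that moment. Indeed, an integration by parts shows that the leading part of \eqref{second} is
\[
-\int_J\frac{\psi(t)}{\dot x(t-1)}\bigl[h_1(x(t-1))h_2(x(t-2))+h_2(x(t-1))h_1(x(t-2))\bigr]dt .
\]
This is a measure on the planar curve $(x(t-1),x(t-2))$, added to its mirror image in the diagonal. It has infinite rank unless the curve runs along itself or along its mirror image. So our first task is to exclude such retracing.

\section{Orbits that retrace an arc}

Write $t\equiv s$ if $t-s$ is zero or a period of $x$. We use an elementary fact about two nonconstant analytic curves $z,\tilde z$. An uncountable set of pairs $(t,s)$ with $z(t)=\tilde z(s)$ contains a pair $(t_0,s_0)$ at which both velocities are nonzero and
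\begin{equation}\label{overlap}
z(t)=\tilde z(\sigma(t))\quad\text{near }t_0,
\end{equation}
where $\sigma$ is an analytic local diffeomorphism with $\sigma(t_0)=s_0$. To see this, discard the countably many pairs with a zero velocity and take a nonisolated point of the rest. The two arcs are then graphs over a common coordinate, and the identity theorem applies.

\begin{lemma}\label{noself}
Let $x$ be an orbit in class {\rm(II)} or {\rm(III)}, and put $z(t)=(x(t-\tau_j))_{j=0}^m$. Only countably many pairs $t\not\equiv s$ satisfy $z(t)=z(s)$.
\end{lemma}

\begin{proof}
Otherwise \eqref{overlap} holds with $\tilde z=z$ and $t_0\not\equiv s_0$. The equation gives $\dot x(\sigma(t))=\dot x(t)$, while differentiating $x(\sigma(t))=x(t)$ gives $\dot\sigma(t)\dot x(\sigma(t))=\dot x(t)$. So $\dot\sigma=1$. By analyticity $s_0-t_0$ is a period, a contradiction.
\end{proof}

\begin{definition}
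An orbit in class {\rm(I)} is simple if $x_t=x_s$ implies $t\equiv s$. Every orbit in class {\rm(II)} is called simple. An orbit in class {\rm(III)} is simple if only countably many pairs $(t,s)$ satisfy
\[
\begin{cases}
x(t)=x(s),\quad t\not\equiv s,&\text{when }n\ge2,\\
(x(t),x(t-1))=(x(s-1),x(s)),&\text{when }n=1.
\end{cases}
\]
\end{definition}

\begin{theorem}\label{simple}
The orbits that are not simple form a negligible set.
\end{theorem}

We prepare for the proof by describing the response to a concentrated perturbation. Let $y(t)=Kx_t$. Call a point $c$ \emph{regular} if $|\dot y(t)|$ is bounded away from zero whenever $y(t)$ is near $c$. Since $\ddot y$ is bounded, $y$ then spends a time $O(\ep)$ in the $\ep$-ball around $c$, uniformly over all unit intervals.

In classes (II) and (III), the points where $y$ or one of its limiting curves has zero velocity form a countable set. All other points are regular, by compactness. So $y(t)$ is regular for all but countably many $t$.

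For $c$ regular, $e\in\R^n$ and a test function $\ph\ge0$ with $\ph(0)>0$, put
\begin{equation}\label{bump}
h_\ep=\ep^{-1}\ph\bigl((\cdot-c)/\ep\bigr)\,e .
\end{equation}
Then $\|h_\ep\|_*=O(1)$. By \eqref{xi}, the corresponding functions $\xi_\ep$ are uniformly bounded, and they are equicontinuous near any $t$ with $y(t)\ne c$. If $y(t)=c$, they change over an interval of length $O(\ep)$ around $t$ by an amount that tends to a positive multiple of $e$. We then say that $\xi_\ep$ \emph{develops a jump} at $t$.

\begin{proof}[Proof of Theorem \ref{simple}]
\emph{Class} (III). For $n\ge2$ put $z=\tilde z=x$. For $n=1$ put $z(t)=(x(t),x(t-1))$ and $\tilde z(t)=(x(t-1),x(t))$. Mark each nonsimple orbit with a pair $(t_0,s_0)$ as in \eqref{overlap}. If $n\ge2$ we have $t_0\not\equiv s_0$, and for a periodic orbit we take $t_0,s_0>5$. The marked orbits again form countably many separable metric spaces, so we may work near one of them.

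For small $(g,a)$, the two arcs formed from $x(\cdot\,;g,a)$ are graphs over a fixed compact interval of a coordinate axis. Let $\Delta(g,a)$ be the difference of the two graph functions. It vanishes for all nearby marked orbits, by analyticity. Up to the change from that coordinate to $t$, the function $D_g\Delta(0,0)h$ is
\begin{equation}\label{normal}
t\mapsto \delta z(t)-\delta\tilde z(\sigma(t))\quad\text{modulo }\dot z(t),
\end{equation}
where $\delta z,\delta\tilde z$ are formed from $\xi$ as $z,\tilde z$ are from $x$. By Lemma \ref{sard}(a), (R2) and (R3), it suffices to make \eqref{normal} develop a jump. We use \eqref{bump} with $c=x(t_1-1)$, where $t_1$ is near $t_0$ and outside a countable set. In particular $c$ is regular, and $\xi_\ep$ develops a jump at $t_1$.

Let $n\ge2$. By Lemma \ref{noself} we may assume $x(\sigma(t_1)-1)\ne c$. So there is no jump at $\sigma(t_1)$, and it remains to choose $e$ not parallel to $\dot x(t_1)$.

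Let $n=1$. We first note that $2$ is not a period of $x$. Otherwise $z$ would solve the planar ODE $\dot z_1=-\mu z_1+f(z_2)$, $\dot z_2=-\mu z_2+f(z_1)$. As $z_1-z_2$ reverses its sign after time one, $z$ would meet the invariant diagonal. Then $x$ would be a nonconstant periodic solution of a scalar ODE, which is impossible. By analyticity we may therefore assume that
\[
x(t_1-2)\ne c,\qquad x(\sigma(t_1)-1)=x(t_1)\ne c,\qquad x(\sigma(t_1)-2)\ne x(\sigma(t_1))=c .
\]
So $\xi_\ep$ develops no jump at $t_1-1$, $\sigma(t_1)$ or $\sigma(t_1)-1$. With $e=1$, the jump of $\delta z-\delta\tilde z\circ\sigma$ at $t_1$ is a nonzero multiple of $(1,0)$. It is not parallel to $\dot z(t_1)$, because $\dot x(t_1-1)\ne0$.

\smallskip
\emph{Class} (I). Periodic orbits are simple. A nonsimple connection reaches $\Gamma^+$ at a first time $t_0\in\R$. For $t<t_0$, the state $x_t$ is visited only once and does not belong to $\Gamma^\pm$, and $\dot x_t\ne0$.

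Fix a rational $T'$ and consider only those connections for which $t_0\le T'<t_0+\frac12$. Near one of them, they are all zeros of
\[
\Delta(g,a,\vartheta)=x_{T'}(\cdot\,;g,a)-\gamma^+_{T'+\vartheta}(\cdot\,;g),
\]
where $\gamma^+(\cdot\,;g)$ is the continuation of $\gamma^+$ and $\vartheta$ is small. Put $t_1=T'-\frac12<t_0$. Choose $K$ with $K\dot x_{t_1}\ne0$. By compactness we can add evaluation points until $c=Kx_{t_1}$ is attained, on the closure of the orbit, only at $x_{t_1}$. Then $c$ is regular, and $h_\ep$ vanishes near $\Gamma^+$ and does not move it. So $D_g\Delta\,h_\ep=(\xi_\ep)_{T'}$, which develops a jump at $\theta=-\frac12$. Lemma \ref{sard}(a) applies again.
\end{proof}

\section{Nondegenerate periodic orbits and transversal connections}

\begin{theorem}\label{trans}
For all $g$ outside a meagre subset of $\G$, the periodic orbits of $F_0+g$ are nondegenerate and its connections between hyperbolic critical elements are transversal. In classes {\rm(II)} and {\rm(III)}, moreover, no period is a rational combination of the delays.
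\end{theorem}

The proof rests on one lemma for first derivatives and one for second derivatives. In both, $x$ is a simple orbit and $\eta,\psi$ are as in Lemma \ref{red}(ii).

\begin{lemma}\label{L1}
Outside the scalar case, $\eta D_g\Phi(0,0)\ne0$.
\end{lemma}

\begin{proof}
Let $y(t)=x_t$ in class (I), and $y(t)=Kx_t$ otherwise. Let $\lambda$ be the image under $y$ of the finite vector measure $\psi\,dt$ on $J$. Suppose that \eqref{first} vanishes on $\G$. Then $\lambda=0$, by uniqueness of Fourier transforms. In class (I) we also use that evaluations at rational points generate the Borel sets of $C$.

So $\lambda$ annihilates every bounded Borel function. Take the indicator of $y(J')$, with $J'$ a short compact interval. Outside a countable set of times, $y$ is injective modulo $\equiv$. Hence $N\int_{J'}\psi\,dt=0$. This forces $\psi=0$ a.e., a contradiction.
\end{proof}

In the scalar case put, for a given time $t_*$,
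\[
c_i=x(t_*-i),\qquad \alpha_i=\dot x(t_*-i),\qquad i=1,2 .
\]
By Lemma \ref{noself} and simplicity, all but countably many $t_*$ have the following properties:
\begin{equation}\label{good}
\begin{split}
&c_1\text{ and }c_2\text{ are regular};\\
&(x(t-1),x(t-2))=(c_1,c_2)\text{ only for }t\equiv t_*;\\
&(x(t-1),x(t-2))\ne(c_2,c_1)\text{ for all }t.
\end{split}
\end{equation}
Given test functions $\ph_1,\ph_2$ on $\R$, we use the perturbations
\begin{equation}\label{pair}
h_i=\ph_i\bigl((\cdot-c_i)/\ep\bigr),\qquad\text{for which }\|h_i\|_*=O(\ep),\quad\|h_i'\|_*=O(1).
\end{equation}

\begin{lemma}\label{L2}
In the scalar case, $\eta D_g^2\Phi(0,0)$ has infinite rank.
\end{lemma}

\begin{proof}
The form \eqref{second} now reads
\[
Q(h_1,h_2)=\int_J\psi(t)\bigl[h_1'u_2(t)+h_2'u_1(t)+f''u_1(t)u_2(t)\bigr]dt,
\]
with $h_i'$ and $f''$ evaluated at $x(t-1)$. Since $\psi$ is analytic, we can choose $t_*$ with \eqref{good} and $\psi(t_*)\ne0$. We can also arrange that $x(t-1)\notin\{c_1,c_2\}$ at the end points of $J$ and at the discontinuity of the $u_i$.

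Insert \eqref{pair}. If $J=\R$, both $\psi$ and $\dot\psi$ decay exponentially, which absorbs the factors $1+|t|$ in \eqref{Xi}. The term with $f''$ is $O(\ep^2)$. Integration by parts and \eqref{Xi} turn the first term into
\begin{align*}
&-\int_Jh_1(x(t-1))\,\frac d{dt}\Bigl[\frac{\psi(t)u_2(t)}{\dot x(t-1)}\Bigr]dt\\
&\qquad=-\int_J\frac{\psi(t)}{\dot x(t-1)}\,h_1(x(t-1))\,h_2(x(t-2))\,dt+O(\ep^2).
\end{align*}
The second term is the same with the indices interchanged.

Divide by $\ep$. The contributions of the unit intervals have a summable bound independent of $\ep$, so we may take the limit on each of them. By \eqref{good}, only the first term contributes, and only at the times $t\equiv t_*$. Substituting $t=t_*+\ep s$ gives
\[
\lim_{\ep\downarrow0}\ep^{-1}Q(h_1,h_2)=-\frac{N\psi(t_*)}{\alpha_1}\int_\R\ph_1(\alpha_1s)\ph_2(\alpha_2s)\,ds .
\]
As $\alpha_1\alpha_2\ne0$, this form in $(\ph_1,\ph_2)$ has infinite rank. Now use (R1) and (R3).
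\end{proof}

\begin{proof}[Proof of Theorem \ref{trans}]
By Theorem \ref{simple} it suffices to work near a simple orbit. There, Lemmas \ref{L1} and \ref{L2} verify the hypothesis of Lemma \ref{sard}(b). Lemma \ref{red}(i) then gives the first assertion.

Next fix $p>0$ and consider the simple orbits of minimal period $p$. Near one of them, they are zeros of \eqref{per} with $a_2=0$. For periodic orbits the two lemmas hold for every $\eta\ne0$, so Lemma \ref{sard}(b) applies to $\Phi(g,a_1,0)$ as well. But $D_{a_1}\Phi$ is never onto at these zeros, since $1$ is always a multiplier. So these orbits form a negligible set. Finally, let $p$ run through the countably many positive rational combinations of the delays.
\end{proof}

\Part{Part III: Hyperbolicity}

\section{Multipliers cannot stay on the unit circle}

\begin{theorem}\label{hyp}
For all $g$ outside a meagre subset of $\G$, every periodic orbit of $F_0+g$ is hyperbolic.
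\end{theorem}

A nondegenerate periodic orbit continues to a branch $x(\cdot\,;g)$, given by the fixed point of a Poincar\'e map with return time $P(g)$ near $Np$. We keep the section, a hyperplane, fixed. By uniqueness of the fixed point, $P(g)/N$ is a period, and for small $g$ it is the minimal one. The operator $M(g)=U(P(g),0)$ is $C^2$ in $g$. Its spectral subspace for the eigenvalues near the unit circle varies continuously, and so does the restriction of $U(p,0)$ to that subspace. Hence \eqref{prime} persists.

Countably many such branches contain all nondegenerate periodic orbits. On each branch, failure of hyperbolicity is a closed condition. In view of Theorem \ref{trans}, it suffices to show that it cannot hold on a nonempty open set $\mathcal U\subset\G$. We assume that it does, and derive a contradiction.

We shrink $\mathcal U$ three times. First we make the number of eigenvalues of $M(g)$ on the unit circle, counted with multiplicity, minimal and hence constant. Next we make the number of distinct ones maximal, so that each is a $C^2$ function of $g$. We pick one, $e^{i\theta(g)}\ne1$, and make its geometric multiplicity minimal and hence constant. Eigenvectors of $M(g)$ and of its adjoint can now be chosen to be $C^2$ in $g$.

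By \eqref{prime}, they generate a nonzero solution $v$ of the variational equation and a nonzero adjoint solution with
\begin{equation}\label{floq}
v(t+p)=\rho v(t),\qquad\psi(t+p)=\rho^{-1}\psi(t),\qquad\rho^N=e^{i\theta}.
\end{equation}
Shrinking further, we may assume that either $\rho$ is nonreal throughout $\mathcal U$, or $\rho=-1$ and $v,\psi$ are real throughout. We may also assume that $\ell_0v_0$ is identically $0$ or identically $1$.

Put $y(t)=Kx_t$ and $Y(t)=Kv_t$, except in the scalar case, where we put
\[
y(t)=(x(t-1),x(t-2)),\qquad Y(t)=(v(t-1),v(t-2)).
\]
In class (I) we need only one $g\in\mathcal U$. For it we choose $K$, by compactness, so that $y$ embeds the circle $\R/p\mathbb Z$ and $K$ is injective on the span of $\dot x_t$, $\Re v_t$, $\Im v_t$ for every $t$. In all cases let
\[
W(t)=Y(t)\wedge\dot y(t)
\]
be the array of $2\times2$ minors. We shall prove three lemmas.

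\begin{lemma}\label{H1}
For all $g\in\mathcal U$ and almost all $t$, we have $\Re\bigl(\psi(t)\otimes W(t)\bigr)=0$.
\end{lemma}

In the other two lemmas the class is (II) or (III), and $g\in\mathcal U$ is such that the orbit is simple and $p$ is not a rational combination of the delays. Such $g$ are dense in $\mathcal U$ by Theorems \ref{simple} and \ref{trans}.

\begin{lemma}\label{H2}
For all $t$ and $j=0,\dots,m$, we have $\Re\bigl(\psi(t+\tau_j)\otimes W(t)\bigr)=0$.
\end{lemma}

\begin{lemma}\label{H3}
The function $W$ does not vanish identically.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{hyp}]
Consider class (I). Eigenvectors for distinct multipliers are independent. So $W(t)$ is real and nonzero if $\rho=-1$, and $\Re W(t),\Im W(t)$ are independent if $\rho$ is nonreal. Either way, Lemma \ref{H1} gives $\psi=0$ a.e., a contradiction.

In the other classes $\psi$ and $W$ are analytic. By Lemma \ref{H3} there are components $\psi_*$ and $W_*$ and an interval on which $\psi_*W_*\ne0$. For $\rho=-1$ this contradicts Lemma \ref{H1}. Let $\rho$ be nonreal. The matrices $A_j$ are real, so Lemma \ref{H2} and \eqref{adj} show that both $\psi_*W_*$ and $\dot\psi_*W_*$ are purely imaginary. Thus $\dot\psi_*/\psi_*$ is real on the interval, and $\psi_*$ has constant argument there. By analyticity, all values of $\psi_*$ lie on one real line through the origin. This contradicts \eqref{floq}.
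\end{proof}

To prove the lemmas we differentiate along the branch. Denote the derivatives of $x,v,\psi,P,\theta$ in a direction $h\in\G$ by $\xi,w,\zeta,P',\theta'$. Then
\begin{align}
\dot\xi-L(t)\xi_t&=h(x_t),\label{v1}\\
\dot w-L(t)w_t&=Dh(x_t)v_t+D^2F(x_t)(\xi_t,v_t),\label{v2}\\
\dot\zeta(t)+\sum_j(\zeta A_j)(t+\tau_j)&=-\sum_j(\psi A_j')(t+\tau_j).\label{v3}
\end{align}
The last equation is for classes (II) and (III). In it, $A_j'(t)$ is the partial derivative of $h$ with respect to $x(t-\tau_j)$, plus a bounded linear function of $\xi_t$.

If $P'=\theta'=0$, a shift over $P$ multiplies $\xi,w,\zeta$ by $1,e^{i\theta},e^{-i\theta}$. On functions with the corresponding property, each left hand side in \eqref{v1}--\eqref{v3} is a Fredholm operator from $W^{1,1}$ to $L^1$, the norms being taken over $[0,P]$. Invert it between a complement of its kernel and its range, and extend the inverse by zero on a complement of the range that consists of smooth functions. This gives three operators $G$, each satisfying
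\begin{equation}\label{G}
\|Gb\|_\infty+\Bigl\|\frac d{dt}Gb-b\Bigr\|_\infty=O(\|b\|_{L^1}).
\end{equation}
There is a subspace $\G_0\subset\G$ of finite codimension on which $P'=\theta'=0$ and on which $\xi,w,\zeta$ are obtained by applying the operators $G$ to the right hand sides. We call these the \emph{$G$-formulas}. They make sense for every smooth $h$.

\begin{proof}[Proof of Lemma \ref{H1}]
In classes (II) and (III) the expression is continuous in $(g,t)$. So we may assume in all classes that the orbit is simple.

\smallskip
\emph{Outside the scalar case.} Differentiate $v_P=e^{i\theta}v_0$ and apply \eqref{green} to \eqref{v2}. This gives
\[
\int_0^P\psi(t)\bigl[Dh(x_t)v_t+D^2F(x_t)(\xi_t,v_t)\bigr]dt+P'\ell_0\dot v_0=i\theta'\ell_0v_0 .
\]
So the left hand side has real part zero. By nondegeneracy, $\xi$ and $P'$ are bounded linear functions of $t\mapsto h(x_t)$. By (R3), every smooth $h$ that vanishes on the curve $y$ therefore satisfies
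\[
\Re\int_0^p\psi(t)Dh(y(t))Y(t)\,dt=0 .
\]
Here we used that the integrand is $p$-periodic, by \eqref{floq}.

For all but countably many $s$, the curve is a single embedded arc near $y(s)$. Let $\nu(t)$ be a smooth real covector with $\nu(t)\dot y(t)=0$, let $e\in\R^n$, and let $\chi$ be a smooth function on $\R/p\mathbb Z$ supported near $s$. A tubular neighbourhood provides a smooth $h$ with
\begin{equation}\label{tube}
h(y(t))=0,\qquad Dh(y(t))=\chi(t)\,e\otimes\nu(t).
\end{equation}
Since $\chi$ is arbitrary, $\Re[(\psi e)(\nu Y)]=0$ a.e.\ near $s$. Every component of $W$ has the form $\nu Y$, so the assertion follows.

\smallskip
\emph{The scalar case.} We differentiate twice, in directions $h_1,h_2\in\G_0$. Subscripts $1$, $2$ and $12$ now refer to these derivatives. The function $\xi_{12}$ solves the variational equation with forcing
\[
h_1'\xi_2+h_2'\xi_1+f''\xi_1\xi_2 .
\]
Here and below, functions of time in a forcing term are evaluated at $t-1$, and derivatives of $f,h_i$ at $x(t-1)$. The initial segment of $\xi_{12}$ is tangent to the section, and $\xi_{12}(t+P)+P_{12}\dot x(t)=\xi_{12}(t)$. By nondegeneracy these conditions determine $P_{12}$ and $\xi_{12}|_{[-1,P]}$ as bounded linear functions of the forcing in $L^1$.

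The forcing for $w_{12}$ is
\begin{align*}
b={}&h_1'w_2+h_1''\xi_2v+h_2'w_1+h_2''\xi_1v\\
&+f''(\xi_1w_2+\xi_2w_1+\xi_{12}v)+f'''\xi_1\xi_2v .
\end{align*}
As above, \eqref{green} gives $\int_0^P\psi b\,dt+P_{12}\ell_0\dot v_0=i\theta_{12}\ell_0v_0$. Using the $G$-formulas for $\xi_i$ and $w_i$, define for all smooth $h_1,h_2$
\[
Q(h_1,h_2)=\Re\Bigl(\int_0^P\psi b\,dt+P_{12}\ell_0\dot v_0\Bigr).
\]
This form vanishes on $\G_0\times\G_0$. By (R3) it has finite rank.

Take $t_*$ as in \eqref{good} and insert \eqref{pair}. By \eqref{G},
\begin{align*}
\xi_i&=O(\ep),&\dot\xi_i(t)&=h_i(x(t-1))+O(\ep),\\
w_i&=O(1),&\dot w_i(t)&=h_i'(x(t-1))v(t-1)+O(1).
\end{align*}
Hence $\xi_{12}$, $P_{12}$ and the second line of $b$ are $O(\ep)$. We integrate each of the other four terms by parts once. There are no boundary terms, by periodicity. Up to $O(\ep)$, the first two terms give
\begin{align*}
-\int_0^P\frac{\psi(t)}{\dot x(t-1)}\Bigl[&h_1(x(t-1))\,h_2'(x(t-2))\,v(t-2)\\
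&+h_1'(x(t-1))\,h_2(x(t-2))\,v(t-1)\Bigr]dt .
\end{align*}
The next two give the same integral with $h_1,h_2$ interchanged. That integral is zero for small $\ep$, by the last line of \eqref{good}.

Substitute $t=t_*+\ep s$ and use
\[
\alpha_1\int_\R\ph_1'(\alpha_1s)\ph_2(\alpha_2s)\,ds=-\alpha_2\int_\R\ph_1(\alpha_1s)\ph_2'(\alpha_2s)\,ds .
\]
Since $W(t_*)=v(t_*-1)\alpha_2-v(t_*-2)\alpha_1$, we obtain
\[
\lim_{\ep\downarrow0}Q(h_1,h_2)=\frac{N\,\Re\bigl(\psi(t_*)W(t_*)\bigr)}{\alpha_1^2}\int_\R\ph_1(\alpha_1s)\ph_2'(\alpha_2s)\,ds .
\]
The integral is a form of infinite rank. By (R1) its coefficient is zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{H2}]
The case $j=0$ is Lemma \ref{H1}. That identity holds on the open set $\mathcal U$, so we may differentiate it. Using the $G$-formulas, define
\[
\Lambda h=\Re\bigl(\zeta\otimes W+\psi\otimes\delta W\bigr)\in C([0,P]),
\]
where $\delta W=\delta Y\wedge\dot y+Y\wedge\delta\dot y$ is formed from $w$ and $\dot\xi$. The function $\Lambda h$ is $P$-periodic. The operator $\Lambda$ vanishes on $\G_0$, so it has finite rank. By (R2) and (R3), a bounded family of functions $\Lambda h$ cannot develop a jump.

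\smallskip
\emph{Outside the scalar case.} Fix $j\ge1$ and use \eqref{tube}, with $\chi$ an approximate Dirac mass at $s$. Let $\nu_j$ be the part of $\nu$ that acts on $x(t-\tau_j)$. For all but countably many $s$ we can arrange that $\nu_j(s)\ne0$. In class (III) this is because $n\ge2$. In class (II) we take $\dot x(s)\ne0$ and adjust $\nu_0$ to satisfy $\nu\dot y=0$.

Now $\xi=0$, and by \eqref{G} both $w$ and $\zeta$ stay bounded. Modulo $p$, the function $\delta W$ can develop jumps only at the times $s+\tau_i$, and $\zeta$ only at the times $s-\tau_i$. By our choice of $p$, the time $s-\tau_j$ differs from all the others. The jump of $\zeta$ there is $-(\psi(s)e)\nu_j(s)$. It follows that
\[
\Re\bigl[(\psi(s)e)\,W(s-\tau_j)\bigr]=0 .
\]

\emph{The scalar case.} Neither $2$ nor $3$ is a period. So for all but countably many $s$, the value $c=x(s)$ is regular and differs from $x(s-2)$ and $x(s-3)$. Take $h=\ph((\cdot-c)/\ep)$, with $\ph$ a test function and $\ph(0)=1$.

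By \eqref{G}, $w$, $\zeta$ and $\dot\xi$ stay bounded. Near $s-1$ and $s-2$ we have $\dot w=O(1)$ and $\dot\xi=O(\ep)$, so $\delta W$ develops no jump at $s$. On the other hand,
\[
\dot\zeta(t)=-\psi(t+1)h'(x(t))+O(1).
\]
So over an interval of length $O(\ep)$ that ends at $s$, the function $\zeta$ changes by $-\psi(s+1)/\dot x(s)+o(1)$. Hence $\Re[\psi(s+1)W(s)]=0$.

In both cases, continuity extends the identity to all times.
\end{proof}

\begin{proof}[Proof of Lemma \ref{H3}]
Suppose that $W=0$. In class (II) and in the scalar case there is then an interval on which $\dot x\ne0$ and
\[
v(t-\tau_j)=\kappa(t)\dot x(t-\tau_j),\qquad j=0,\dots,m,
\]
for a scalar function $\kappa$. The variational equation gives $\dot v=\kappa\ddot x$, so $\dot\kappa=0$. By analyticity $v$ is a multiple of $\dot x$, contrary to $\rho\ne1$.

In class (III) with $n\ge2$ we have $v=\kappa\dot x$ wherever $\dot x\ne0$. The variational equation now reads
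\[
\dot\kappa(t)\dot x(t)=\bigl(\kappa(t-1)-\kappa(t)\bigr)\bigl(\ddot x(t)+\mu\dot x(t)\bigr).
\]
As before, $\kappa$ cannot be constant on an interval. So $\ddot x$ is parallel to $\dot x$ on an interval, and by analyticity $x$ moves on a straight line. A periodic orbit on a line is not simple, a contradiction.
\end{proof}

\section{From analytic perturbations to residual sets}

\begin{proof}[Proof of Theorem \ref{main}]
For $R\in\mathbb N$, let $\mathcal K_R$ be the set of equations in the given class for which (i) and (ii) hold for all solutions with $\sup|x|\le R$. We show that $\mathcal K_R$ is a dense $G_\delta$.

\smallskip
\emph{Density.} Start from any equation. In classes (II) and (III), first make $f$ smooth. By Sard's theorem, adding a small constant makes all zeros of $F$ on the constant functions nondegenerate. Finitely many of them have norm at most $R+1$. We change the linear part at each of these by a small perturbation that vanishes at the equilibrium, cut off by a function of $\phi(-1)$.

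In classes (I) and (II), replace $L$ by $\phi\mapsto s\phi(0)+L(e^{-s\,\cdot}\phi)$. This shifts all characteristic roots by $s$, and gives hyperbolicity for small $s\ne0$. In class (III), replace $Df$ by $Df+sI$. An imaginary root $i\omega$ then requires $\beta+s=(\mu+i\omega)e^{i\omega}$ for an eigenvalue $\beta$ of $Df$. Taking imaginary parts shows that this happens for only countably many $s$.

So we can make all equilibria of norm at most $R$ hyperbolic, and this is an open condition. In classes (II) and (III) we next approximate $f$ by a polynomial. Call the result $F_0$. By Theorems \ref{trans} and \ref{hyp}, there are arbitrarily small $g\in\G$ with $F_0+g\in\mathcal K_R$.

\smallskip
\emph{The $G_\delta$ property.} By Lemma \ref{crit}, an equation lies outside $\mathcal K_R$ exactly when, for some integer $j$, it has a solution on $\R$ with $\sup|x|\le R$ of one of the following kinds:
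\begin{itemize}
\item[--] an equilibrium that is not hyperbolic;
\item[--] a solution with oscillation at least $1/j$ and a period $P\in[2,j]$, such that $U(P,0)$ has at least two eigenvalues on the unit circle, counted with multiplicity;
\item[--] a solution satisfying \eqref{tail} that has an adjoint solution with $\|\ell_0\|\ge1/j$ and $\|\ell_t\|\le je^{-|t|/j}$.
\end{itemize}
For fixed $j$, each kind defines a closed set of equations. Indeed, along a convergent sequence of equations, the Arzel\`a--Ascoli theorem gives a subsequence on which the solutions and periods converge. The operators $U(t,s)$ then converge in norm. The first two conditions pass to the limit by upper semicontinuity of the spectrum and of multiplicities. For the third, take weak$^*$ limits of the $\ell_t$ at integer times. These are norm limits, because $\ell_t=\ell_{t+1}U(t+1,t)$ and $U(t+1,t)$ is compact.

Hence $\bigcap_R\mathcal K_R$ is residual.

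\smallskip
\emph{Unstable manifolds.} In classes (II) and (III), consider for each $j$ the equations that have one of the following:
\begin{itemize}
\item[--] two solutions on $\R$, bounded by $j$, with $x_j=\tilde x_j$ and $|x(0)-\tilde x(0)|\ge1/j$;
\item[--] a solution $x$ and a solution $v$ of its variational equation, both bounded by $j$ on $\R$, with $v_j=0$ and $|v(0)|\ge1/j$.
\end{itemize}
These equations form a closed set. It contains no polynomial $f$, by Lemma \ref{analytic}, and so it is nowhere dense.

We also need this for solutions that are defined and bounded only on $(-\infty,j]$, since orbits in an unstable manifold may be unbounded in forward time. Closedness is unchanged. The proof of Lemma \ref{analytic} for $x$ and $(x,v)$ works equally well in the space of bounded continuous functions on $(-\infty,0]$, because these equations contain no advanced arguments. So, outside a meagre set, the semiflow and its derivative are injective on every local unstable manifold for as long as they are defined. This is the last assertion.
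\end{proof}

\section{Discussion}

The usual consequences of the Kupka--Smale property now hold for generic equations of Mackey--Glass type. Only finitely many periodic orbits have amplitude and period below a given bound, since such orbits, together with the equilibria, form a compact family of isolated objects. A connection from $\Gamma^-$ to $\Gamma^+$ can exist only if
\[
\dim W^u(\Gamma^-)>\mathop{\rm codim}W^s_{\rm loc}(\Gamma^+),
\]
since $D_a\Phi$ is onto and time translation lies in its kernel. In particular, no equilibrium has a homoclinic orbit. Every connection persists under small perturbations.

The choice of topology matters little. In classes (II) and (III), membership of $\mathcal K_R$ depends only on $f$ in a bounded set. The approximations can therefore be cut off, and Theorem \ref{main} also holds for the Whitney topology.

We have not treated class (I) with finite smoothness. The Sard--Smale theorem requires more derivatives as the unstable dimension grows, and smoothing a functional on $C$ is a separate problem. Nor have we treated the neutral and renewal equations of \cite{DVL}. For neutral equations, Poincar\'e maps are no longer smooth, and the jump developed by $\xi_\ep$ returns at every atom of the resolvent of the difference operator. The computations of Sections 6--8 would have to follow all these echoes.

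\appendix
\section{Half orbits in local invariant manifolds}

We use the stable and unstable manifold theorem for a hyperbolic fixed point of a $C^r$ map that depends $C^r$ on a parameter. The local manifolds are $C^r$ graphs, jointly with the parameter, and they contain all half orbits that stay nearby. In suitable norms the map contracts the stable manifold and has a contracting inverse on the unstable one. For the application to retarded equations, see \cite[Chapter 10]{HVL} and \cite{DGVW}.

For a hyperbolic periodic orbit we apply this theorem to a Poincar\'e map $\mathcal P_g$ whose return time is a multiple of the period exceeding $r$. For an equilibrium we use a time map, and take the section to be all of $C$. Following the semiflow from and to the section gives $W^u_{\rm loc}$, of finite dimension, and $W^s_{\rm loc}$, of finite codimension.

Along a half orbit in one of these manifolds, let $\phi_i$ be the successive points on the section and $t_i$ the corresponding times. The $\phi_i$ are iterates of a uniform contraction. So their first and second derivatives with respect to $g$ and the starting point are bounded in $i$, and those of $t_i$ are $O(1+|i|)$. Write $x_t=S_g(t-t_i)\phi_i$, with $t-t_i$ bounded and larger than $r$. Then we see that
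\begin{equation}\label{poly}
\text{the first and second derivatives of $x_t$ grow at most polynomially in $|t|$.}
\end{equation}

\begin{proof}[Proof of Lemma \ref{crit}]
Only first derivatives are needed here. For large $t$, the operators $U$ induce exponentially expanding isomorphisms between the finite dimensional spaces $C/T_{x_t}W^s_{\rm loc}$. For large $-t$, they induce exponentially contracting maps between the spaces $C/T_{x_t}W^u_{\rm loc}$. Both statements hold on $\Gamma^\pm$ by hyperbolicity, and nearby by continuity.

Let $\ell_T\ne0$ annihilate the sum in the definition of transversality. The first statement lets us continue it forward as an exponentially decaying adjoint solution. The second shows that $\ell_TU(T,t)$ decays exponentially as $t\to-\infty$.

Conversely, by \eqref{green} and \eqref{poly}, an exponentially decaying adjoint solution annihilates both summands for all large $T$. If they span $C$, it is zero. This applies in particular along a hyperbolic critical element.
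\end{proof}

\begin{proof}[Proof of Lemma \ref{red} for a connection]
Take $r>\max(1,\dim W^u_{\rm loc}(\Gamma^-))$. Take $T$ so large that, by \eqref{tail}, all nearby connections lie in the local manifolds for $|t|\ge T$. Parametrize the backward half orbits near $x$ in $W^u_{\rm loc}(\Gamma^-)$ by $a$, which consists of the unstable coordinate of $\phi_0$ and, if $\Gamma^-$ is periodic, the time $t_0$. Continuing them forward defines $x(t;g,a)$.

Choose a complement $E$ of $T_{x_T}W^s_{\rm loc}(\Gamma^+)$ that consists of smooth functions. Let $\Phi(g,a)$ be the unique small element of $E$ for which
\[
x^+_T:=x_T(\cdot\,;g,a)-\Phi(g,a)
\]
lies in the local stable manifold for $F+g$. Let $x^+$ be the solution on $[T,\infty)$ that starts there. Assertion (i) is immediate.

Extend $\eta$ by zero on $T_{x_T}W^s_{\rm loc}$. By the preceding proof it generates an exponentially decaying adjoint solution. Put $\xi^+=D_gx^+h$, and let $\Xi(t)=\xi_t$ for $t<T$ and $\Xi(t)=\xi_t^+$ for $t\ge T$. Differentiate $\Phi=x_T-x_T^+$ once and twice, and apply \eqref{green} on $(-\infty,T]$ and on $[T,\infty)$. The terms at infinity vanish by \eqref{poly}. This proves \eqref{first} and \eqref{second}.

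It remains to prove (iii). By \eqref{voc}, the derivatives in the direction $h$ satisfy
\[
\delta\phi_{i+1}=D\mathcal P_0(\phi_i)\delta\phi_i+O(\|h\|_*),\qquad
\delta t_{i+1}-\delta t_i=O(\|\delta\phi_i\|+\|h\|_*).
\]
The operators $D\mathcal P_0(\phi_i)$ are close to a hyperbolic operator. So a bounded solution of the first recursion on a half line is controlled by the forcing and by one component of $\delta\phi_0$. This is the unstable component for a backward half line and the stable component for a forward one.

On the backward half orbit, that component and $\delta t_0$ vanish because $a$ is fixed. Hence $\xi_t=O((1+|t|)\|h\|_*)$ for $t\le T$, and \eqref{xi} follows.

On the forward half orbit, every functional that annihilates $T_{x_T}W^s_{\rm loc}$ continues with exponential decay. By \eqref{green} and \eqref{poly}, its value on $\xi_T^+$ is $O(\|h\|_*)$. These functionals separate $E$, so $D_g\Phi(0,0)h=\xi_T-\xi_T^+$ is $O(\|h\|_*)$, and so is $\xi_T^+$. The recursion now gives $\xi_t^+=O((1+t)\|h\|_*)$.

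The estimate for $\dot u$ in \eqref{Xi} follows from the variational equation, except for $T<t<T+1$. There we use in addition that $\xi_T-\xi_T^+$ lies in the finite dimensional space $E$ of smooth functions. The only possible discontinuity of $u$ is at $T$.
\end{proof}

\end{document}
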